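# Hardy's conjecture holds for almost every convex body

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$, almost every smooth convex body $K$ of positive curvature satisfies
$$\#(\mathbb Z^d\cap RK)=\operatorname{vol}(K)R^d+O(R^{(d-1)/2+\varepsilon})\quad\text{for all }R\ge1 .$$
The exponent is optimal. For each fixed body, such as the ball, and almost every lattice, we obtain the exponent $\frac{d-1}{2}+\frac{d-1}{2(d^2+d-1)}$. This improves Schmidt's exponent $d/2$ from 1960 and is within $1/(2d+4)$ of Götze's conjecture. In the plane it equals $3/5$. As an application we count horospheres in $\mathrm{SO}(d)\backslash \mathrm{SL}_d(\mathbb R)$.

## 1. Introduction

An *oval* is a compact convex set $K\subset\mathbb R^d$, $d\ge 2$, with $0$ in its interior and with $C^\infty$ boundary of everywhere positive Gaussian curvature. Equivalently, its support function $h_K(\xi)=\max_{v\in K}v\cdot\xi$ is positive and smooth for $\xi\neq0$, with Hessian positive definite on $\xi^\perp$. Put
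$$E_K(R)=\#(\mathbb Z^d\cap RK)-\operatorname{vol}(K)R^d .$$
Hlawka [Hl] proved that $E_K(R)=\Omega(R^{(d-1)/2})$ for every oval. The best one can hope for is therefore
$$E_K(R)\ll_{K,\varepsilon}R^{(d-1)/2+\varepsilon}\qquad\text{for all }R\ge1,\ \varepsilon>0. \tag{H}$$
For the disc this is Hardy's conjecture [Ha], and it is expected for all planar ovals (see [ISS]). For $d\ge4$ it fails for the ball. Götze [Gö1] conjectured that it holds for the ball when $\mathbb Z^d$ is replaced by a generic lattice (see [Ke]).

### Previous results

We list exponents of $R$, ignoring $\varepsilon$.

* **All ovals.** Huxley [Hu] obtained $131/208=0.629\ldots$ for $d=2$. Guo [Gu] obtained $231/158$ for $d=3$, $61/26$ for $d=4$, and $d-2+O(1/d)$ in general.
* **Special ovals.** For the disc, the recent preprint [CGZZ] reaches $209/335=0.623\ldots$. For the ball in $\mathbb R^3$, Heath-Brown's $21/16$ has recently been improved slightly [GS]. For ellipsoids with $d\ge5$, Götze [Gö2] obtained $d-2$.
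* **Almost all lattices.** Schmidt [S1] obtained $d/2$, as Jarník [Ja] had for almost all diagonal ellipsoids.
* **Averages.** The exponent $(d-1)/2$ is known in various mean square senses. Kelmer [Ke] proved it for the ball in mean square over compact sets of lattices. He deduced it for almost every lattice along any fixed exponentially growing sequence of radii.

To my knowledge, no oval in any dimension was known to satisfy (H), and for $d\geq4$ Schmidt's exponent had not been improved.

### New results

Let $h_0$ be the support function of an oval. Let $Y_1,Y_2,\dots$ be a basis of the real spherical harmonics, extended to be homogeneous of degree one. Choose $c_j>0$ with $\sum_j c_j\|Y_j\|_{C^m(S^{d-1})}<\infty$ for every $m$. Assume that the sum for $m=2$ is so small that
$$h_\omega=h_0+\sum_j\omega_jc_jY_j$$
is the support function of an oval $K_\omega$ for every $\omega\in[-1,1]^{\mathbb N}$. Take the $\omega_j$ independent and uniformly distributed.

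**Theorem A.** *Almost surely, $K_\omega$ satisfies* (H). *The same holds if only the harmonics of even degree are used.*

If $h_0$ is real analytic and the $c_j$ decrease fast enough, then $K_\omega$ has real analytic boundary. So real analytic ovals satisfying (H) are $C^\infty$-dense among all ovals. The same is true within the centrally symmetric ovals.

**Theorem B.** *Let $K$ be any oval. For almost every lattice $\Lambda\subset\mathbb R^d$ of covolume one, every $\varepsilon>0$ and all $R\ge1$,*
$$\#(\Lambda\cap RK)=\operatorname{vol}(K)R^d+O_{K,\Lambda,\varepsilon}(R^{\vartheta_d+\varepsilon}),\qquad \vartheta_d=\frac{d-1}2+\frac{d-1}{2(d^2+d-1)} .$$

Thus $\vartheta_2=3/5$, $\vartheta_3=12/11$, $\vartheta_4=30/19$ and $\vartheta_5=60/29$. When $K$ is the ball, this bounds the remainder in Weyl's law for almost every flat torus. Theorem B does not prove Götze's conjecture: it reduces the gap in the exponent from $1/2$ to less than $1/(2d+4)$. Neither theorem applies to any individually specified body and lattice.

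Druţu and Peyerimhoff [DP] count the $\mathrm{SL}_d(\mathbb Z)$-translates of the horosphere $\{P:P(e_d)=1\}$ in the symmetric space $\mathcal P_d$ of positive definite quadratic forms of determinant one. In the notation below, their error exponents are $231/158$ for $d=3$, $61/26$ for $d=4$, and $d-2$ for $d\ge5$, at every base point. For generic base points we get the following.

**Corollary.** *Let $d\ge3$, and give $\mathcal P_d$ the metric of* [DP]. *For almost every $P\in\mathcal P_d$, the number of these horospheres meeting the ball $B(P,t)$ is*
$$\frac{\operatorname{vol}(B^d)}{2\zeta(d)}R^d+O_{P,\varepsilon}(R^{\vartheta_d+\varepsilon}),\qquad R=e^{\frac t2\sqrt{(d-1)/d}},$$
*where $B^d$ is the Euclidean unit ball.*

Both theorems follow from a result on finite-dimensional families. Let $(K_x)_{x\in U}$ be ovals, where $U\subset\mathbb R^m$ is open and $h(x,\xi)=h_{K_x}(\xi)$ is smooth on $U\times(\mathbb R^d\setminus\{0\})$. Call the family *$k$-ample* if, for all $x\in U$ and $\theta\in S^{d-1}$, the functions
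$$h(x,\cdot),\ \partial_{x_1}h(x,\cdot),\ \dots,\ \partial_{x_m}h(x,\cdot)$$
on $S^{d-1}$ span all $k$-jets at $\theta$. Put
$$p_2=2(d+1),\qquad p_k=k(k+1)\quad(k\ge3),\qquad \Delta_k=\frac{d-1}{dp_k-2}.$$

**Theorem C.** *Suppose the family is $k$-ample, $k\ge2$. For every compact $U_0\subset U$, every $\varepsilon>0$ and all $T\ge2$,*
$$\Big\|\sup_{T\le R\le 2T}|E_{K_x}(R)|\Big\|_{L^6(U_0,dx)}\ll T^{(d-1)/2+\Delta_k+\varepsilon}.$$
*Consequently, for almost every $x$, we have $E_{K_x}(R)\ll_{x,\varepsilon}R^{(d-1)/2+\Delta_k+\varepsilon}$ for all $R\ge1$ and $\varepsilon>0$.*

### Method

After Poisson summation, the frequencies $|\xi|\asymp N$ give an exponential sum. Passing from its $L^p$ norm in $(R,x)$ to a supremum over $R\asymp T$ costs $(TN)^{1/p}$. With $p=2$ this gives the exponent $d/2$. Ampleness allows us to decouple the sum according to the direction of $\xi$, with much larger $p$.

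The stopping scale is important. For small $N$ we stop when a typical sector contains $O(1)$ frequencies. For large $N$ we stop when the corresponding cap of $RK$ has volume about one. In both cases the pieces are bounded pointwise by the number of lattice points in a tube of bounded volume. That number has essentially bounded moments up to order $d$, which is exactly what the decoupling inequalities require.

The passage from $L^p$ bounds to maximal bounds is familiar from local smoothing, and Wooley [Wo] used mean value theorems similarly for Weyl sums. Lemma 2 adapts the induction on scales of Pramanik–Seeger [PS] and Beltran–Hickman–Sogge [BHS]. Caps of unit volume go back to Voronoi's Farey dissection.

Throughout, $n=d-1$ and $e(s)=e^{2\pi is}$. The value of $\varepsilon$ may change from line to line.

## 2. Consequences of Theorem C

Given $\theta\in S^{d-1}$, choose orthonormal coordinates $\xi=(\xi',\xi_d)\in\mathbb R^n\times\mathbb R$ with $\theta=(0,1)$. If $u$ is homogeneous of degree one, its $k$-jet on the sphere at $\theta$ and the $k$-jet of $t\mapsto u(t,1)$ at $0$ correspond by a linear isomorphism. Write
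$$y=(r,x),\qquad f(y,t)=r\,h(x,(t,1)),\qquad r>0 .$$
Then $k$-ampleness says that, for every $\theta$,
$$y\longmapsto\big(\partial_t^\alpha f(y,0)/\alpha!\big)_{|\alpha|\le k}\quad\text{is a submersion.}\tag{2.1}$$

**Proof of Theorem A.** Fix $k$. Choose $m$ so that the span of $Y_1,\dots,Y_m$ contains all even harmonics of degree at most $2k$. On the sphere, these span the homogeneous polynomials of degree $2k$. In the chart above they therefore give all functions $P(t)(1+|t|^2)^{1/2-k}$ with $\deg P\le2k$, and hence all $k$-jets.

So for each fixed $(\omega_j)_{j>m}$, the family parametrized by $(\omega_1,\dots,\omega_m)\in(-1,1)^m$ is $k$-ample. By Theorem C and Fubini's theorem, almost surely $E_{K_\omega}(R)\ll R^{(d-1)/2+\Delta_k+\varepsilon}$. Intersect these events over all $k$ and use $\Delta_k\to0$. ∎

**Proof of Theorem B.** We show that the family $(gK)_{g\in \mathrm{GL}_d(\mathbb R)}$ is $2$-ample. Fix $g$ and let $h=h_{gK}$. The body $(I+sB)gK$ has support function $h(\xi+sB^{\mathsf T}\xi)$. Hence the parameter derivatives span all the products $\xi_a\,\partial_bh(\xi)$.

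Put $F(t)=h(t,1)$. On the plane $\xi=(t,1)$, the coordinates $\xi_a$ become $t_1,\dots,t_n,1$, and
$$\partial_dh=F-t\cdot\nabla F=F(0)+O(|t|^2),\qquad \nabla_{\xi'}h=\nabla F(0)+\nabla^2F(0)\,t+O(|t|^2).$$
Since $F(0)>0$ and $\nabla^2F(0)$ is invertible, the span of the $\partial_bh$ contains functions $u_0=1+O(|t|^2)$ and $u_b=t_b+O(|t|^2)$ for $1\le b\le n$. The leading terms of $u_0$, $t_au_0$ and $t_au_b$ are all the monomials of degree at most two. This proves $2$-ampleness.

Now $\frac{d-1}2+\Delta_2=\vartheta_d$ and $\#(g^{-1}\mathbb Z^d\cap RK)=\#(\mathbb Z^d\cap RgK)$. The almost sure conclusion of Theorem C is invariant under multiplying $g$ by a positive scalar. It therefore holds for almost every $g\in \mathrm{SL}_d(\mathbb R)$. ∎

**Proof of the Corollary.** By [DP, §5], for large $t$ the number in question is half the number of primitive $v\in\mathbb Z^d$ with $P(v)\le R^2$. By Möbius inversion and Theorem B, for almost every $P$ the latter number is
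$$\sum_{j\le C_PR}\mu(j)\Big(\operatorname{vol}(B^d)(R/j)^d+O\big((R/j)^{\vartheta_d+\varepsilon}\big)\Big).$$
Since $\vartheta_d>1$, the errors sum to $O(R^{\vartheta_d+\varepsilon})$. Completing the main sum costs $O(R)$. ∎

## 3. Decoupling

Let $\gamma_l(u)=(u^\alpha)_{1\le|\alpha|\le l}$ for $u\in[0,1]^n$. Let $2\le q\le p<\infty$ and $\beta\ge0$. Call $(l,p,q,\beta)$ *admissible* if the following holds. Whenever $M$ is a power of two, $\kappa$ runs over the dyadic cubes of side $1/M$ in $[0,1]^n$, and $f_\kappa$ has Fourier support within distance $M^{-l}$ of $\gamma_l(\kappa)$, we have
$$\Big\|\sum_\kappa f_\kappa\Big\|_p\ll_\varepsilon M^{n\beta+\varepsilon}\Big(\sum_\kappa\|f_\kappa\|_p^q\Big)^{1/q}.\tag{3.1}$$

**Lemma 1.** *The following are admissible:*

* **(D1)** $l=2$, $\ p=2(d+1)$, $\ q=p/3$, $\ \beta=\frac12-\frac1q$;
* **(D2)** $l\ge2$, $\ p\ge l(l+1)$, $\ q=2$, $\ \beta=\frac12-\frac{l(l+1)}{2p}$.

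*Proof.* For $n=1$, (D2) is the Bourgain–Demeter–Guth theorem [BDG], interpolated as usual with the trivial $L^\infty$ bound. See [GLYZ] for the formulation with Fourier supports. For general $n$, apply it successively to the curves $(u_a,u_a^2,\dots,u_a^l)$, $a=1,\dots,n$, freezing the other variables each time.

For (D1) we use the theorem of Guo, Oh, Zhang and Zorin-Kranich [GOZZ, Theorem 1.1]. For the graph of $D$ quadratic forms in $n$ variables, it gives (3.1) with $n\beta$ replaced by
$$\Gamma=\max_{0\le j\le n,\ 0\le D'\le D}\Big[j\Big(1-\frac1p-\frac1q\Big)-i\Big(\frac12-\frac1p\Big)-\frac{2(D-D')}p\Big].$$
Here $i=i(j,D')\le j$ is the least number of variables on which $D'$ independent linear combinations of the forms can depend, after restriction to a $j$-dimensional subspace and a linear change of variables.

Our forms span all quadratic forms, so restriction to a subspace is surjective. Counting dimensions gives $2(D-D')\ge j(j+1)-i(i+1)$. With $p=2(n+2)$ and $q=p/3$ we obtain
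$$p\Gamma\le\max_{0\le i\le j\le n}\big[j(2n-1-j)-i(n-i)\big]\le n(n-1)=pn\Big(\frac12-\frac1q\Big).\qquad∎$$

We need a version for nonlinear phases. All cubes below are half-open and parallel to the axes.

**Lemma 2.** *Suppose $f$ satisfies (2.1) at $y_0$. There are balls $V$ about $y_0$ and $W$ about $0$ with the following property. For each admissible $(l,p,q,\beta)$ with $l\le k$, and each $\varepsilon>0$, there is $c>0$ for which the following holds.*

*Let $X\ge2$, and let*
$$F(y)=\sum_ja_j(y)\,e\big(X\lambda_jf(y,t_j)\big)$$
*be a sum of $O(X^d)$ terms with $|\lambda_j-1|\le c$, $t_j\in W$, $a_j\in C_c^\infty(V)$ and $\partial^\mu a_j\ll_\mu1$. Write $F_\tau$ for the subsum with $t_j\in\tau$. Suppose $X^{-1/l}\le\rho\le\rho'\le4$, with $\rho'/\rho$ a power of two. If a cube $\tau$ of side $\rho'$ is partitioned into cubes $\sigma$ of side $\rho$, then for every $B>0$*
$$\|F_\tau\|_p\ll X^\varepsilon(\rho'/\rho)^{n\beta}\Big(\sum_{\sigma\subset\tau}\|F_\sigma\|_p^q\Big)^{1/q}+X^{-B}.$$

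*Proof.* For $s$ near $0$, put $z_\alpha=\partial_t^\alpha f(y,s)/\alpha!$ for $|\alpha|\le l$. By (2.1), we may adjoin linear functions $\tilde z$ of $y$ so that $(z,\tilde z)$ are coordinates near $y_0$. Choose $V$ and $W$ so small that, for all $s\in2W$ and $l\le k$, these are coordinates on $2V$, with uniform bounds on all derivatives of the coordinate map and its inverse.

Fix a small $\eta>0$ and then a large power of two $M$. Choose $c$ so that $c\,|\gamma_l|\le M^{-l}/2$ on $[0,1]^n$. We may assume that $X$ is large.

*One step.* Let $\pi=s+[0,\delta)^n$ meet $W$, where $X^{-1/l+\eta}\le\delta\le X^{-\eta}$. Partition $\pi$ into cubes $\kappa$ of side $\delta/M$. We claim that
$$\|F_\pi\|_p\le M^{n\beta+2\eta}\Big(\sum_{\kappa\subset\pi}\|F_\kappa\|_p^q\Big)^{1/q}+O_B(X^{-B})\quad\text{for all }B.\tag{3.2}$$
Write $t_j=s+\delta u_j$. Taylor's theorem gives
$$f(y,t_j)=\sum_{|\alpha|\le l}z_\alpha\delta^{|\alpha|}u_j^\alpha+\delta^{l+1}g_j(z,\tilde z),$$
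where each derivative of $g_j$ is uniformly bounded. Freeze $z_0$ and $\tilde z$, and put $v_\alpha=X\delta^{|\alpha|}z_\alpha$ for $1\le|\alpha|\le l$. The $j$th term of $F_\pi$ becomes
$$b_j(v)\,e\big(\lambda_j\gamma_l(u_j)\cdot v\big),\qquad b_j=a_j\,e\big(X\lambda_jz_0+X\lambda_j\delta^{l+1}g_j\big).$$
For $|\mu|\ge1$,
$$\partial_v^\mu a_j\ll(X\delta^l)^{-|\mu|},\qquad \partial_v^\mu\big(X\delta^{l+1}g_j\big)\ll\delta\,(X\delta^l)^{1-|\mu|}.$$
Both are $O(X^{-\eta|\mu|})$, so $\partial_v^\mu b_j\ll_\mu X^{-\eta|\mu|}$. The support of $b_j$ has volume $X^{O(1)}$. Hence, for all $B$,
$$\widehat{b_j}(\zeta)\ll_BX^{O(1)}(1+X^\eta|\zeta|)^{-B}.$$
Cutting $\widehat{b_j}$ off smoothly to the fixed ball $|\zeta|\le M^{-l}/2$ therefore changes $b_j$ by $O_B(X^{-B})$ in $L^p$.

After this change, the $j$th term has Fourier support within $M^{-l}$ of $\gamma_l(u_j)$, by the choice of $c$. Apply (3.1) in $v$ and undo the change. Then take the $L^p$ norm in $(z_0,\tilde z)$, using Minkowski's inequality and $q\le p$, and return to the variable $y$. This gives (3.2) with the constant $C_\eta M^{n\beta+\eta}$, where $C_\eta$ does not depend on $M$. We choose $M$ so that $M^\eta\ge C_\eta$, which proves the claim.

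*Iteration.* Iterate (3.2) through the scales between $\rho'$ and $\rho$ that lie in $[X^{-1/l+\eta},X^{-\eta}]$. This costs at most $(\rho'/\rho)^{n\beta+2\eta}$. Cross the remaining scales at both ends by the triangle inequality and Hölder's inequality, at a cost of $O_M(X^{2n\eta})$. There are $X^{O(1)}$ error terms, each multiplied by at most $X^{O(1)}$, so their total is negligible. Finally take $\eta$ small in terms of $\varepsilon$. ∎

## 4. Lattice points in thin tubes

Let $\Lambda$ denote $\mathbb Z^d$ written in arbitrary orthonormal coordinates. It is self-dual and has covolume one. For $Q\ge1$ and $t\in\mathbb R^n$, put
$$B_t=\{\xi:\ |\xi_d|\le2Q,\ \ |\xi'-\xi_dt|_\infty\le2Q^{-1/n}\},\qquad \nu(t)=\#(\Lambda\cap B_t)\ge1 .$$
The tube $B_t$ has volume $4^d$.

**Lemma 3.** $\displaystyle\int_{[-2,2]^n}\nu(t)^d\,dt\ll_d\log(2Q)$.

*Proof.* Put $b=Q^{-1/n}$, so that $Q=b^{1-d}$. Let $L$ be the real span of $\Lambda\cap B_t$, and let $j=\dim L$. If $j=0$ then $\nu(t)=1$. Otherwise let $H\ge1$ be the covolume of $\Lambda\cap L$ in $L$.

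The symmetric convex set $B_t\cap L$ contains $j$ independent lattice vectors, so its $j$-fold dilate contains a fundamental domain for $\Lambda\cap L$. Comparing volumes gives
$$\nu(t)\ll\operatorname{vol}_j(B_t\cap L)/H .$$
In particular $\nu(t)\ll1$ if $j=d$.

Suppose $1\le j\le d-1$, and let $\alpha\ll1$ be the distance from $(t,1)$ to $L$. Each $\xi\in B_t$ is within $O(b)$ of $\xi_d(t,1)$. Hence the points of $B_t\cap L$ satisfy $|\xi_d|\ll\min(Q,b/\alpha)$, and
$$\nu(t)\ll b^{j-1}\min(Q,b/\alpha)/H .$$
In particular $\nu(t)\ll Q$ in all cases. Moreover, if $\nu(t)>\mu$ and $\mu$ exceeds a suitable constant, then $1\le j\le d-1$ and
$$H\ll b^{j-d}/\mu,\qquad \alpha\ll b^j/(H\mu).$$

For a fixed $L$, the set of $t\in[-2,2]^n$ with $\operatorname{dist}((t,1),L)\le\alpha_0$ has measure $O(\alpha_0^{d-j})$. Indeed, the corresponding points $\lambda(t,1)$, $1\le\lambda\le2$, lie in a bounded part of the $2\alpha_0$-neighbourhood of $L$.

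By Schmidt [S2], there are $O(H_0^d)$ rational $j$-dimensional subspaces with $H\le H_0$. The sum of $H^{j-d}$ over these subspaces is therefore $O(H_0^j)$. It follows that
$$\operatorname{meas}\{t\in[-2,2]^n:\nu(t)>\mu\}\ll\sum_{j=1}^{d-1}\Big(\frac{b^j}\mu\Big)^{d-j}\Big(\frac{b^{j-d}}\mu\Big)^j\ll\mu^{-d}.$$
Integrate against $\mu^{d-1}d\mu$ over $1\le\mu\ll Q$. ∎

## 5. The maximal estimate

Fix a $k$-ample family with $k\ge2$, a point $y_0=(r_0,x_0)$, and a direction $\theta$. Use the coordinates and the function $f$ of §2, and write $\Lambda$ for $\mathbb Z^d$ in these coordinates.

**Proposition 4.** *There are balls $V$ about $y_0$ and $W\subset[-\frac12,\frac12]^n$ about $0$ with the following property. Let $a(y,\zeta)$ be smooth and supported in*
$$\{y\in V,\ \ \zeta=\lambda(t,1),\ \ t\in W,\ \ \tfrac14\le\lambda\le4\}.$$
*For $T\ge2$ and $N\ge1$, put*
$$G(y)=N^{-(d+1)/2}\sum_{\xi\in\Lambda}a(y,\xi/N)\,e\big(Tr\,h(x,\xi)\big),\qquad G^*(x)=\sup_r|G(r,x)| .$$
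*Then*
$$\|G^*\|_{6}\ll_\varepsilon(TN)^\varepsilon\,T^{\Delta_k},$$
*uniformly for $a$ in a bounded subset of $C^\infty$.*

*Proof.* The assertion is trivial for bounded $N$. By a partition of unity in $\lambda$ with $O_\varepsilon(1)$ pieces, and a change of $N$ by a bounded factor, we may assume that $N\ge2$ and that $|\lambda-1|\le c$ on the support of $a$. Here $c\le\frac12$ is small enough for the finitely many cases of Lemma 2 used below. Put
$$X=TN,\qquad Q=\min\big(N,\,T^{(d-1)/(d+1)}\big),\qquad \rho=Q^{-d/n}.$$
For $\xi=N\lambda(t,1)$, the phase is $X\lambda f(y,t)$, as in Lemma 2.

Choose $\psi\in C_c^\infty((0,1)^n)$ whose translates by $\frac12\mathbb Z^n$ sum to one. After splitting into $2^n$ sums, it suffices to treat $\sum_\sigma G_\sigma$, which we again call $G$. Here $\sigma=t_\sigma+[0,\rho)^n$ runs over those cubes of a single grid that meet $W$, and $G_\sigma$ is the original sum with the extra factor $\psi((\xi'/\xi_d-t_\sigma)/\rho)$. This factor does not depend on $y$, so Lemma 2 still applies.

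**Step 1: the $L^2$ bound.** We claim that
$$\sum_\sigma\|G_\sigma\|_2^2\ll N^{-1}.\tag{5.1}$$
Let $\phi(y,\xi)=r\,h(x,\xi)$. By (2.1), the vectors $\nabla_yf,\ \partial_{t_1}\nabla_yf,\dots,\partial_{t_n}\nabla_yf$ are independent at $(y_0,0)$. Thus $\zeta\mapsto\nabla_y\phi(y_0,\zeta)$ is an immersion at $(0,1)$. If $V$, $W$ and $c$ are small, homogeneity gives
$$|\nabla_y(\phi(y,\xi)-\phi(y,\tilde\xi))|\gg|\xi-\tilde\xi|$$
on $V$, for all frequencies $\xi,\tilde\xi$ that occur. All $y$-derivatives of this difference are $O(|\xi-\tilde\xi|)$. By integration by parts, the two corresponding terms of $G$ have inner product
$$\ll N^{-d-1}(1+T|\xi-\tilde\xi|)^{-d-1}.$$
There are $O(N^d)$ frequencies, so summing gives (5.1).

**Step 2: the pointwise bound.** With $\nu$ as in §4, we claim that
$$\|G_\sigma\|_\infty\ll Q^{-(d+1)/2}\,\nu(t_0)\qquad\text{for every }t_0\in\sigma.\tag{5.2}$$
If $N=Q$, every frequency in $G_\sigma$ satisfies $0<\xi_d\le2Q$ and $|\xi'-\xi_dt_0|_\infty\le2Q\rho=2Q^{-1/n}$. Then (5.2) is the trivial bound.

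Now suppose $N>Q$, so that $T=Q^{(d+1)/n}$. Then
$$T\rho=Q^{1/n},\qquad T\rho^2=Q^{-1},\qquad Z:=X\rho^2=N/Q\ge1 .$$
Fix $y$ and write $f(t)=f(y,t)$. Apply Poisson summation and substitute $\xi=N\lambda(t_0+\rho u,1)$. This gives
$$G_\sigma(y)=N^{n/2}\rho^n\sum_{v\in\Lambda}\iint\tilde a(u,\lambda)\,e\big(Z\lambda[g(u)-w'\cdot u-w_d]\big)\,du\,d\lambda .$$
The amplitude $\tilde a$ has bounded derivatives and is supported in $|u|_\infty\le1$, $|\lambda-1|\le c$. The other quantities are
$$g(u)=\rho^{-2}\big(f(t_0+\rho u)-f(t_0)-\rho\nabla f(t_0)\cdot u\big),$$
$$w'=Q^{-1/n}\big(v'-T\nabla f(t_0)\big),\qquad w_d=Q\big(v'\cdot t_0+v_d-Tf(t_0)\big).$$

The function $g$ has bounded derivatives. Its Hessian is uniformly positive definite because $K_x$ is an oval. For bounded $w=(w',w_d)$, stationary phase in $u$ bounds the integral by $O(Z^{-n/2})$. For large $|w|$, the $(u,\lambda)$-gradient of the phase has size $\gg Z|w|$ and the higher derivatives are $O(Z|w|)$. The integral is then $O((Z|w|)^{-d-1})$. Since
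$$N^{n/2}\rho^nZ^{-n/2}=T^{-n/2}=Q^{-(d+1)/2},$$
we obtain
$$|G_\sigma(y)|\ll Q^{-(d+1)/2}\sum_{v\in\Lambda}(1+|w|)^{-d-1}.$$

The points $w$ form a translate of a lattice $\mathcal L$ of covolume one, whose dual is
$$\mathcal L^*=\big\{\big(Q^{1/n}(\xi'-\xi_dt_0),\ \xi_d/Q\big):\xi\in\Lambda\big\}.$$
Take a nonnegative Schwartz function that is at least $1$ on the unit cube and has Fourier support in $[-1,1]^d$. Poisson summation with this function shows that every unit cube contains
$$\ll\#(\mathcal L^*\cap[-1,1]^d)\le\nu(t_0)$$
of the points $w$. Summing over unit cubes proves (5.2).

Each $\sigma$ lies in $[-2,2]^n$ and has volume $Q^{-d}$. So (5.2) and Lemma 3 give
$$\Big(\sum_\sigma\|G_\sigma\|_\infty^s\Big)^{1/s}\ll X^\varepsilon Q^{d/s-(d+1)/2}\qquad(1\le s\le d).\tag{5.3}$$
The case $s=1$ shows that
$$\|G^*\|_\infty\ll X^\varepsilon Q^{(d-1)/2}.\tag{5.4}$$

**Step 3: interpolation.** Define $A$ by $TQ=Q^A$. The definition of $Q$ gives
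$$X\ge Q^A,\qquad A\ge 2d/n .$$
Let $(p,q)$ be as in (D1) or (D2), and define $s$ by $\frac1q=\frac1p+\frac1s\big(1-\frac2p\big)$. Then $s=d$ in case (D1) and $s=2$ in case (D2), so (5.3) applies in both cases.

We use $\|G_\sigma\|_p\le\|G_\sigma\|_\infty^{1-2/p}\|G_\sigma\|_2^{2/p}$, Hölder's inequality, (5.1) and (5.3):
$$\Big(\sum_\sigma\|G_\sigma\|_p^q\Big)^{1/q}\ll X^\varepsilon Q^{(d/s-(d+1)/2)(1-2/p)}N^{-1/p}=X^{\varepsilon-1/p}\,Q^{-d(1/2-1/q)}\,Q^{A/p-1/2}.\tag{5.5}$$

Since $G$ is compactly supported in $r$, the fundamental theorem of calculus and Hölder's inequality give
$$\|G^*\|_p^p\le p\,\|G\|_p^{p-1}\|\partial_rG\|_p .$$
The function $X^{-1}\partial_rG$ is a sum of the same type as $G$, with amplitude $X^{-1}\partial_ra+2\pi i\,h(x,\zeta)a$. Hence each bound for $\|G\|_p$ that follows from (5.5) and Lemma 2 gives a bound for $\|G^*\|_p$ larger by a factor $X^{1/p}$. This cancels the factor $X^{-1/p}$ in (5.5). All our exponents satisfy $p\ge6$, and $G^*$ has bounded support, so $\|G^*\|_6\ll\|G^*\|_p$.

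**Step 4: decoupling.** We start from a cube of side $2^j\rho\in(2,4]$ that contains $W$ and is a union of grid cubes. The errors $X^{-B}$ in Lemma 2 are negligible. Note that $\rho\ge Q^{-2}$.

*(i) Any $A$.* We have $X\rho^2\ge Q^{A-2d/n}\ge1$. So Lemma 2 with (D1) decouples $G$ down to scale $\rho$, at the cost $X^\varepsilon Q^{d(1/2-1/q)}$. By (5.5),
$$\|G^*\|_6\ll X^\varepsilon Q^{A/p_2-1/2}.\tag{5.6}$$

*(ii) $k\ge3$ and $A\ge2k$.* Now $X\rho^k\ge Q^{A-2k}\ge1$. Lemma 2 with (D2), $l=k$ and $p=p_k$ decouples down to scale $\rho$ at the cost $X^\varepsilon$. Thus
$$\|G^*\|_6\ll X^\varepsilon Q^{A/p_k-1/2}.\tag{5.7}$$

*(iii) $k\ge3$ and $4\le A<2k$.* Put $l=\lfloor A/2\rfloor+1$ and $p=l(l+1)$. Then
$$3\le l\le k,\qquad l\le2(l-1)\le A<2l .$$
Let $\rho_1$ be the least number $2^j\rho$, $j\ge0$, that is at least $Q^{-A/l}$. Then $\rho_1\ge X^{-1/l}$. Since $d-nA/l=1-n(A/l-1)\le2-A/l$, we have
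$$(\rho_1/\rho)^n\ll1+Q^{d-nA/l}\ll Q^{2-A/l}.$$

First decouple to scale $\rho_1$ using (D2) in degree $l$, for which $\beta=0$. Then decouple each piece to scale $\rho$ using (D2) in degree $l-1$ with the same $p$, for which $\beta=1/(l+1)$. The second step is allowed because $X\rho^{l-1}\ge Q^{A-2(l-1)}\ge1$. By (5.5),
$$\|G^*\|_6\ll X^\varepsilon\,Q^{\frac{2-A/l}{l+1}+\frac A{l(l+1)}-\frac12}=X^\varepsilon\,Q^{\frac2{l+1}-\frac12}\le X^\varepsilon .$$

**Step 5: conclusion.** Suppose $k\ge3$ and $A<2k$. If $A\ge4$, then (iii) gives $\|G^*\|_6\ll X^\varepsilon$. If $A<4$, then $A\ge2d/n$ forces $d\ge3$. In that case $A<d+1=p_2/2$, and (5.6) gives $\|G^*\|_6\ll X^\varepsilon$.

In all remaining cases, combine (5.4) with (5.6) if $k=2$, and with (5.7) if $k\ge3$. With $p=p_k$ this gives
$$\|G^*\|_6\ll X^\varepsilon\min\big(Q^{(d-1)/2},\ T^{1/p}Q^{1/p-1/2}\big).$$
The first expression increases with $Q$ and the second decreases. Both equal $T^{\Delta_k}$ at $Q=T^{2/(dp-2)}$. ∎

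## 6. Proof of Theorem C

We may assume that $T$ is large. Let $\varphi\ge0$ be smooth, even, of integral one, and supported in the unit ball. Put $\eta=T^{-d}$ and $\varphi_\eta=\eta^{-d}\varphi(\cdot/\eta)$, and let
$$\mathcal N_x(R)=\sum_{v\in\mathbb Z^d}(1_{RK_x}*\varphi_\eta)(v).$$
The bodies $K_x$, $x\in U_0$, contain a common ball about the origin. By convexity there is therefore a constant $C$ such that
$$\mathcal N_x(R-C\eta)\le\#(\mathbb Z^d\cap RK_x)\le\mathcal N_x(R+C\eta).$$
Poisson summation now gives
$$\sup_{T\le R\le2T}|E_{K_x}(R)|\ll1+T^d\sup_{1/2\le r\le3}\Big|\sum_{\xi\in\mathbb Z^d\setminus\{0\}}\widehat{1_{K_x}}(rT\xi)\,\widehat\varphi(\eta\xi)\Big|.\tag{6.1}$$

We use the classical formula, valid for $|\xi|\ge1$,
$$\widehat{1_{K_x}}(\xi)=b_+(x,\xi)\,e(-h(x,\xi))+b_-(x,\xi)\,e(h(x,-\xi)),\qquad \partial_x^\mu\partial_\xi^\alpha b_\pm\ll_{\mu,\alpha}|\xi|^{-(d+1)/2-|\alpha|},$$
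with bounds locally uniform in $x$. It follows from the divergence theorem and stationary phase with parameters; see [Hl] and [So, §§1.1–1.2]. After complex conjugation in the first term and the substitution $\xi\mapsto-\xi$ in the second, both resulting sums have the phase $Tr\,h(x,\xi)$.

Insert a smooth dyadic partition of unity in $|\xi|$. Insert also a finite smooth partition of unity on the compact set $[\frac12,3]\times U_0\times S^{d-1}$, subordinate to the neighbourhoods given by Proposition 4. Since $\widehat\varphi$ is a Schwartz function, the block $|\xi|\asymp N$ contributes to (6.1) a bounded number of terms
$$T^{(d-1)/2}(1+\eta N)^{-1}G^*(x).$$
Here $G$ is as in Proposition 4, with amplitudes bounded in $C^\infty$ uniformly in $T$ and $N$. By Minkowski's inequality, the $L^6(U_0)$ norm of (6.1) is
$$\ll1+T^{(d-1)/2+\Delta_k}\sum_{N=1,2,4,\dots}\frac{(TN)^\varepsilon}{1+T^{-d}N}\ll T^{(d-1)/2+\Delta_k+(d+1)\varepsilon}.$$
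This proves the first assertion.

By Chebyshev's inequality, the set of $x\in U_0$ for which the supremum exceeds $T^{(d-1)/2+\Delta_k+\varepsilon}$ has measure $O(T^{-\varepsilon})$. Apply the Borel–Cantelli lemma with $T=2^j$. Then let $\varepsilon\to0$ along a sequence and exhaust $U$ by compact sets. This proves the second assertion. ∎

**Remark.** For $d\ge3$ and $N\ge T^{1/d}$ we have $A\le d+1$, and (5.6) gives $\|G^*\|_6\ll X^\varepsilon$. So in Theorem B the frequencies $|\xi|\gg R^{1/d}$ already satisfy the bound predicted by Götze. In these dimensions only the smaller frequencies remain to be treated.
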